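\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\scrE}{\mathcal{E}}
\newcommand{\scrH}{\mathcal{H}}
\newcommand{\scrL}{\mathcal{L}}
\newcommand{\scrM}{\mathcal{M}}
\newcommand{\scrN}{\mathcal{N}}
\newcommand{\scrP}{\mathcal{P}}
\newcommand{\scrV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{\mathsf{r}}
\newcommand{\dd}{\,d}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
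\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\title[Counting circles beyond the Lax--Phillips exponent]{Counting circles in Kleinian packings\\ beyond the Lax--Phillips exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mathcal P$ be a bounded Kleinian circle packing whose residual set has
dimension $\delta$. We show that the number of circles in $\mathcal P$ of radius
at least $T^{-1}$ is a finite sum of spectral main terms plus
$O(T^{\theta+\varepsilon})$, where
$\theta=\max\{1,\delta(\delta+1)/(\delta+2)\}$. For every packing, $\theta$ is
smaller than the Lax--Phillips exponent $(\delta+1)/2$ recently obtained by
Edwards. In particular, every bounded Apollonian packing has
$cT^\delta+O(T^{1+\varepsilon})$ such circles.

The proof writes the count as a pairing of two waves on a hyperbolic
$3$-manifold. We bound the energy which these waves leave near the convex core
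by an induction on the frequency.
\end{abstract}
\maketitle

\section{Introduction}
Let $\scrP$ be a bounded Kleinian circle packing. As in \cite{Edwards}, this is
an infinite family of circles $C\subset\widehat\CC$ bounding pairwise disjoint
open disks $D_C$, such that
\begin{enumerate}[(1)]
\item the union of the disks is dense and contains $\infty$;
\item its complement $\Lambda$ is the limit set of a geometrically finite group
  $\Gamma<\PSL(2,\CC)$.
\end{enumerate}
The critical exponent $\delta$ of $\Gamma$ is the Hausdorff dimension of
$\Lambda$ \cite{Sullivan}, and $1<\delta<2$. Writing $\rad(C)$ for the radius of
$C$, we put
\[
  N_{\scrP}(T)=\#\{C\in\scrP:\rad(C)\ge T^{-1}\},\qquad
  Z_{\scrP}(s)=\sum_{C\in\scrP}\rad(C)^s .
\]

Let $\scrL$ be the non-negative Laplacian on $\scrM=\Gamma\backslash\HH^3$, and
let $\scrE\subset(1,\delta]$ be the finite set of $s_0>1$ for which $s_0(2-s_0)$
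is an eigenvalue of $\scrL$. Edwards \cite[Theorem~1.5]{Edwards} proved that
$Z_{\scrP}$ is meromorphic for $\Ree s>1$, with at most simple poles, all in
$\scrE$, and that
\begin{equation}\label{eq:edwards}
  Z_{\scrP}(\sigma+it)\ll|t|/(\sigma-1)\qquad(1<\sigma\le2,\ |t|\ge1).
\end{equation}
Let $c_{s_0}=s_0^{-1}\Res_{s=s_0}Z_{\scrP}(s)$, and define the error term
\[
  E_{\scrP}(T)=N_{\scrP}(T)-\sum_{s_0\in\scrE}c_{s_0}T^{s_0}.
\]
He showed that $c_\delta>0$ and, up to logarithms, that $E_{\scrP}(T)$ is
$O(T^{(\delta+1)/2})$ pointwise and $O(T^{(\delta+2)/3})$ in mean square
\cite[Corollary~1.7]{Edwards}. In particular, $N_{\scrP}(T)\ll T^\delta$. We
lower both exponents, and also the exponent of $|t|$ in \eqref{eq:edwards}.

It is convenient to work with the sum of the radii
\[
  A(y)=\sum_{\rad(C)\ge e^{-y}}\rad(C),\qquad\text{for which}\qquad
  \frac{Z_{\scrP}(s)}{s-1}=\int_{\RR}A(y)e^{-(s-1)y}\dd y
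\]
when $\Ree s>\delta$. Fix $a\in C_c^\infty((-2,2))$ with $0\le a\le1$ and $a=1$
on $[-1,1]$. The circles of radius about $T^{-1}$ are detected by
\begin{equation}\label{eq:B}
  B(t,T)=\int_{\RR}A(y)\,(a*a)(y-\log T)\,e^{ity}\dd y .
\end{equation}

\begin{thm}\label{thm:main}
Let $\eps>0$.
\begin{enumerate}[(i)]
\item For $1<\sigma\le\delta$ and $|t|\ge1$,
  \[
    Z_{\scrP}(\sigma+it)\ll_{\scrP,\sigma,\eps}|t|^{\delta-\sigma+\eps}.
  \]
\item Let $\max\{\delta,\sqrt2\}\le\beta<2$. For $T\ge2$ and $T^\eps\le U\le T$,
  \begin{align*}
    \int_U^{2U}|B(t,T)|\dd t
    &\ll_{\scrP,\beta,\eps}T^\eps\bigl(U^{\beta/2}T^{\beta/2-1}+U^{\beta-2/\beta}\bigr),\\
    \int_U^{2U}|B(t,T)|^2\dd t
    &\ll_{\scrP,\beta,\eps}T^\eps U^{\beta-2}\bigl(UT^{\beta-2}+U^{\beta-2/\beta}\bigr).
  \end{align*}
\end{enumerate}
\end{thm}

A smoothing argument turns part \textit{(ii)} into our counting result.

\begin{cor}\label{cor:count}
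Let
\[
  \theta=\max\Bigl\{1,\frac{\delta(\delta+1)}{\delta+2}\Bigr\},\qquad
  \theta_2=\max\Bigl\{1,\frac{\delta^2}{\delta+1}\Bigr\}.
\]
For every $\eps>0$ and $T,X\ge2$,
\begin{equation}\label{eq:count}
  N_{\scrP}(T)=\sum_{s_0\in\scrE}c_{s_0}T^{s_0}+O_{\scrP,\eps}(T^{\theta+\eps})
\end{equation}
and
\begin{equation}\label{eq:ms}
  \Bigl(\frac1X\int_X^{2X}|E_{\scrP}(T)|^2\dd T\Bigr)^{1/2}\ll_{\scrP,\eps}X^{\theta_2+\eps}.
\end{equation}
\end{cor}

For all $1<\delta<2$ we have $\theta<(\delta+1)/2$ and
$\theta_2<(\delta+2)/3$. Moreover, $\theta=1$ when $\delta\le\sqrt2$, and
$\theta_2=1$ when $\delta\le(1+\sqrt5)/2$. The exponent $1$ is the one attached
to the continuous spectrum of $\scrL$.

For Apollonian packings, $\delta=1.30568\ldots<\sqrt2$ \cite{VW}. Kelmer,
Kontorovich, and Lutsko \cite{KKL} showed that their full symmetry group has only
one eigenvalue below $1$, so $\delta$ is the only pole of $Z_{\scrP}$ in
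$\Ree s>1$; see \cite[Remarks~1.11 and~1.12]{Edwards}.

\begin{cor}\label{cor:apollonian}
For every bounded Apollonian packing $\scrP$ and every $\eps>0$,
\[
  N_{\scrP}(T)=c_\delta T^{\delta}+O_{\scrP,\eps}(T^{1+\eps}).
\]
\end{cor}

When $\delta>\sqrt2$, we reach the exponent $1$ for almost every position of the
point at infinity. For $x\in\widehat\CC\setminus\Lambda$, let $\scrP_x$ be the
image of $\scrP$ under a M\"obius map sending $x$ to $\infty$. It is well defined
up to similarity.

\begin{prop}\label{prop:ae}
For every $\scrP$ and Lebesgue almost every $x$, we have
$E_{\scrP_x}(T)\ll_{\scrP_x,\eps}T^{1+\eps}$ for all $\eps>0$.
\end{prop}

\begin{rmk}
We do not prove that $E_{\scrP}(T)\ll T^{1+\eps}$ for \emph{every} packing with
$\delta>\sqrt2$. Nor do we claim that $1$ is the true exponent when
$\delta\le\sqrt2$. A smaller exponent would continue $Z_{\scrP}$ to a pole-free
strip on the left of $\Ree s=1$; see \cite{JN} for conjectures of this kind for
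surfaces.
\end{rmk}

\begin{rmk}
\leavevmode
\begin{enumerate}[(1)]
\item The asymptotic $N_{\scrP}(T)\sim c_\delta T^\delta$ is due to Kontorovich
  and Oh \cite{KO} for Apollonian packings, and to Oh and Shah \cite{OS} in
  general. Power savings were obtained by Lee and Oh \cite{LO}, Vinogradov
  \cite{Vin}, Pan \cite{Pan}, and Kontorovich and Lutsko \cite{KL}. In the
  Apollonian case the error exponent is $1.1834\ldots$ in \cite{KKL} and
  $1.1528\ldots$ in \cite{Edwards}. The latter is the exponent of the orbit count
  of Lax and Phillips \cite{LP}.
\item Chatzakos and Dimakis \cite{CD} and Voskou \cite{Voskou} recently obtained
  square-root error terms in counting problems for lattices, for almost every
  base point. Proposition~\ref{prop:ae} is an analogue of their results, and like
  them it rests on an $L^2$ bound in the base point.
  Corollaries~\ref{cor:count} and~\ref{cor:apollonian} have no exceptional set.
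\item The waves attached to planes, and the kernel which propagates them, are
  adapted from \cite{Edwards}. Dyatlov and Zahl \cite{DZ} propagate for time
  $(1-\eps)\log t$ in order to localize a wave of frequency $t$ near the limit
  set. Section~\ref{sec:waves} is a version of their idea which allows cusps.
  Sums over pairs of orbits were used to count resonances on surfaces by Naud
  \cite{Naud}, and were combined with an average over the frequency by Soares
  \cite{Soares}.
\item The main new step is Proposition~\ref{prop:recursion}. The mean energy at
  frequency $U$ is bounded by the number of pairs of circles whose radii, seen
  from a point near $\Lambda$, agree to relative accuracy $1/U$. We pass to a
  coarser accuracy, and bound the coarser count by the energy at lower
  frequencies. This is similar in spirit to the high--low method of Guth,
  Solomon, and Wang \cite{GSW}.
\end{enumerate}
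\end{rmk}

\begin{rmk}\label{rmk:normalize}
The function $Z_{\scrP}$ and its residues do not depend on $\Gamma$, so we may
pass to a subgroup of finite index and assume that $\Gamma$ is torsion-free. Then
$\infty$ has trivial stabilizer. We write points of the upper half-space as
$\zeta+hj$. After shrinking $\scrP$ by a dilation, we may also assume that all
radii are less than $1$, and that the $\Gamma$-translates of the horoball
$\{h\ge1\}$ are disjoint.
\end{rmk}

\textbf{Organization:} Section~\ref{sec:geometry} collects the geometric
estimates. In Section~\ref{sec:waves} we define the waves and show that their
energy near the convex core essentially decreases with time. Its mean over the
frequency is bounded in Section~\ref{sec:mean}. Theorem~\ref{thm:main} is proved
in Section~\ref{sec:bounds}, and Corollary~\ref{cor:count} and
Proposition~\ref{prop:ae} in the appendix.

\section{Planes, horospheres and the convex hull}\label{sec:geometry}

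Until the end of Section~\ref{sec:bounds} we fix $\beta\in(\delta,2)$. The
numbers $\eps>0$ (small) and $Q,R\ge1$ are arbitrary but fixed. Implied constants
may depend on all of these and on $\scrP$ and $\Gamma$. So may the radius $R'$,
which can increase from line to line. A smooth function is \emph{tame} if its
covariant derivatives of each order $k\ge0$ are $O_k(1)$.

We realize $\HH^3$ as the sheet $\{p\cdot p=1,\ p_0>0\}$ for the form
$p\cdot q=p_0q_0-p_1q_1-p_2q_2-p_3q_3$. A \emph{source of type}
$\kappa\in\{1,0,-1\}$ is a vector $v$ with $v\cdot v=-\kappa$, and with $v_0>0$
if $\kappa\le0$. We define functions $\rho_v$ and $w_v$ on $\HH^3$ by
\[
  p\cdot v=\tfrac12\bigl(e^{\rho_v(p)}-\kappa e^{-\rho_v(p)}\bigr),\qquad
  w_v=\tfrac12\bigl(e^{\rho_v}+\kappa e^{-\rho_v}\bigr),
\]
with $\rho_v\ge0$ if $\kappa=-1$. The set $K_v=\{\rho_v\le0\}$ is a half-space, a
horoball or a point, and $\rho_v$ is the signed distance from its boundary. Let
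$n_v=-\nabla\rho_v$, and let $p[v,\tau]$ be the point at distance $\tau$ from $p$
in the direction $n_v(p)$. At every $p\ne v$,
\begin{equation}\label{eq:v}
  v=(p\cdot v)p+w_vn_v
  =\tfrac12e^{\rho_v}(p+n_v)-\tfrac\kappa2e^{-\rho_v}(p-n_v).
\end{equation}

For $z\in\HH^3$ and $x\in\partial\HH^3$, let $x_z$ be the null vector
representing $x$ with $z\cdot x_z=1$. Thus $\log(p\cdot x_z)=\rho_{x_z/2}(p)$. We
identify $\partial\HH^3$ with the unit tangent sphere at $z$, write $\omega_z$
for its area measure, and write $\Lambda_z(\eta)$ for the $\eta$-neighbourhood of
$\Lambda$ in this sphere.

Suppose that $x_z\cdot v=1/r>0$, and use upper half-space coordinates
$p=\zeta+hj$ in which $z=j$ and $x=\infty$. There is then $c\in\CC$ such that
\begin{equation}\label{eq:uhs}
  p\cdot x_z=\frac1h,\qquad
  p\cdot v=\frac{|\zeta-c|^2+h^2-\kappa r^2}{2rh}.
\end{equation}
For $\kappa\ge0$, replacing $|\zeta-c|$ by $\rho_v$ gives
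\begin{equation}\label{eq:vol}
  d\vol=r\,w_v\,h^{-2}\dd\rho_v\dd h\dd\arg(\zeta-c),\qquad \rho_v\ge\log(h/r).
\end{equation}

\begin{lem}\label{lem:phase}
Let $v,v'$ be sources of types $\kappa,\kappa'$, and let $\vartheta(p)$ be the
angle between $n_v(p)$ and $n_{v'}(p)$. Let $b$ be tame and compactly supported,
with support at distance at least $1$ from any of these sources which is a point.
Suppose that on $\supp b$,
\[
  \vartheta\ge\vartheta_0>0,\qquad
  |\kappa|e^{-2\rho_v}+|\kappa'|e^{-2\rho_{v'}}\ll\vartheta .
\]
Then, for positive $t\asymp t'$ and every $N\ge0$,
\[
  \int_{\HH^3}b\,e^{i(t\rho_v-t'\rho_{v'})}\dd\vol\ll_N(t\vartheta_0)^{-N}\vol(\supp b).
\]
\end{lem}
\begin{proof}
Fix $q\in\supp b$, and put $n=n_v(q)$, $\mu=\kappa e^{-2\rho_v(q)}$ and
$u(p)=\rho_v(p)-\rho_v(q)$. By \eqref{eq:v},
\[
  e^{u(p)}-\mu e^{-u(p)}=p\cdot(q+n)-\mu\,p\cdot(q-n).
\]
The derivatives of $u$ at $q$ are therefore smooth functions of $n$ and $\mu$,
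and $\mu$ stays in a compact subset of $(-1,\infty)$. Hence, for $k\ge1$, we have
$\nabla^k\rho_{v'}\ll1$ and $\nabla^k(\rho_v-\rho_{v'})\ll\vartheta$ on
$\supp b$. The phase $\Psi=t\rho_v-t'\rho_{v'}$ thus satisfies
\[
  |\nabla^k\Psi|\ll t\vartheta+|t-t'|\asymp|\nabla\Psi|,
\]
and each integration by parts along $\nabla\Psi$ gains a factor
$O((t\vartheta_0)^{-1})$.
\end{proof}

We use two $\Gamma$-invariant families of sources. The family $\scrV^1$ consists
of the vectors $v_C$, $C\in\scrP$, for which $K_{v_C}$ is the half-space over
$D_C$. We write $\rho_C=\rho_{v_C}$ and $\Pi_C=\partial K_{v_C}$. The family
$\scrV^0$ is $\Gamma v_\infty$, where $K_{v_\infty}=\{h\ge1\}$. The letter
$\scrV$ stands for either family. In both cases the sets $K_v$ have disjoint
interiors.

The convex hull of $\Lambda$ is $\scrH=\{p:\rho_C(p)\ge0\text{ for all }C\}$. Its
closed $R$-neighbourhood $\scrN_R$ is convex, and is bounded in the Euclidean
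sense since $\infty\notin\Lambda$. The convex core $\Gamma\backslash\scrH$ has
finite volume, and its totally geodesic boundary has finite area. Hence
\begin{equation}\label{eq:corevol}
  \vol(\Gamma\backslash\scrN_\tau)\ll e^{2\tau}\qquad(\tau\ge0).
\end{equation}
We fix a tame function $0\le\chi_R\le1$ of $\dist(p,\scrH)$ which equals $1$ on
$\scrN_R$ and vanishes outside $\scrN_{R+1}$.

\begin{lem}\label{lem:sources}
Let $p\in\HH^3$, $X\ge1$ and $v,v'\in\scrV$.
\begin{enumerate}[(i)]
\item There are $O(X^2)$ sources in $\scrV$ with $\rho_v(p)\le\log X$.
\item If $v\ne v'$, then $\ell(v,v'):=\sqrt{-(v-v')\cdot(v-v')}\ge1$. If also
  $\rho_v(p)$ and $\rho_{v'}(p)$ are within $2$ of $\log X$, then
  $\vartheta(p)\asymp\ell(v,v')/X$.
\item If $p\in\scrN_R$ and $0\le\tau\le\rho_v(p)+2$, then
  $p[v,\tau]\in\scrN_{R'}$.
\end{enumerate}
\end{lem}
\begin{proof}
Each $K_v$ counted in \textit{(i)} contains a unit ball within distance
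$\log X+2$ of $p$, and these balls are disjoint. For \textit{(ii)}, \eqref{eq:v}
gives
\[
  \ell(v,v')^2=4w_vw_{v'}\sin^2\frac\vartheta2-4\kappa\sinh^2\frac{\rho_v-\rho_{v'}}2 .
\]
At the midpoint of the common perpendicular this reads $\ell=2w_v\ge1$, and
tangent circles are a limiting case. The same identity then gives the estimate
for $\vartheta$.

For \textit{(iii)}, by convexity it is enough to show that the point of
$\partial K_v$ nearest to $p$ is at bounded distance from $\scrH$. This is clear
for planes, since $\Pi_C\subset\scrH$. For $v=v_\infty$ the point stays in a
compact set, since $\scrN_R$ is Euclidean bounded. The other horoballs follow by
invariance.
\end{proof}

The size of the limit set enters through the $\Gamma$-invariant function
\[
  \Phi(z)=\sum_{C\in\scrP}e^{-\beta\rho_C(z)} .
\]
It is locally bounded by \eqref{eq:uhs}, because $Z_{\scrP}(\beta)<\infty$.

\begin{lem}\label{lem:weight}
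For $z\in\scrN_R$, $X\ge1$ and $\eta>0$,
\[
  \#\{v\in\scrV:\rho_v(z)\le\log X\}\ll X^\beta\Phi(z),\qquad
  \omega_z(\Lambda_z(\eta))\ll\eta^{2-\beta}\Phi(z).
\]
The function $\Phi$ is integrable on $\Gamma\backslash\scrN_R$, and so is
$\Phi^3$ if $\beta>4/3$.
\end{lem}
\begin{proof}
The first bound is immediate for $\scrV^1$. For $\scrV^0$, fix a point $o$ on one
of the planes $\Pi_C$. Since $\scrN_R$ is Euclidean bounded and invariant,
$\dist(z,\gamma o)\le\rho_{\gamma v_\infty}(z)+O(1)$. The points $\gamma o$ are
uniformly separated and lie on the planes. The number of them on $\Pi_C$ within
distance $\log X+O(1)$ of $z$ is $O(Xe^{-\rho_C(z)})$. As this number is an
integer, it is also $O(X^\beta e^{-\beta\rho_C(z)})$, and we sum over $C$.

Seen from $z$, the disk $D_C$ is a cap of radius $O(q)$, where
$q=e^{-\rho_C(z)}$. It meets $\Lambda_z(\eta)$ in a set of area
$\ll\min\{q^2,q\eta\}\le q^\beta\eta^{2-\beta}$. Since $\Lambda$ has area zero,
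the second bound follows.

The set $\Gamma\backslash\scrN_R$ is the union of a compact set and finitely many
cusp ends \cite{Bowditch}. Move one cusp to $\infty$. Its stabilizer is a group
$\Theta$ of translations of rank $k\in\{1,2\}$, acting cocompactly on
$\Lambda\setminus\{\infty\}$. At most two of the disks are now half-planes, and
they contribute $O(1)$ to $\Phi$ on $\scrN_R$. The other disks are disjoint from
their translates, so they have bounded radii $r_C$, and they have representatives
modulo $\Theta$ in a bounded set. The sum of $r_C^\beta$ over the representatives
is finite because $\Phi$ is finite. If $c_C$ denotes the centre, then for large
$h$ we obtain from \eqref{eq:uhs}
\[
  \Phi(\zeta+hj)\ll1+\sum_{C\bmod\Theta}\ \sum_{m\in\Theta}
  \Bigl(\frac{r_Ch}{|\zeta-c_C-m|^2+h^2}\Bigr)^\beta\ll1+h^{k-\beta}
\]
on $\scrN_R$. So $\Phi$ is bounded in the cusps of rank one. In a cusp of rank
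two, $\Phi^n$ is integrable if $\int_1^\infty h^{n(2-\beta)-3}\dd h$ converges,
that is, if $n(2-\beta)<2$.
\end{proof}

\section{Waves and their local energy}\label{sec:waves}

For $t,X\ge1$, define
\[
  u_{v,t,X}=\frac{a(\rho_v-\log X)}{w_v}\,e^{it\rho_v},\qquad
  f_{t,X}=\sum_{v\in\scrV}u_{v,t,X},\qquad
  e_R(t,X)=\int_{\Gamma\backslash\scrN_R}|f_{t,X}|^2\dd\vol .
\]
The $\Gamma$-invariant function $f_{t,X}$ is a wave of frequency $t$ which has
travelled for time $\log X$, and $e_R(t,X)$ is its energy near the convex core.
We add a superscript $0$ or $1$ when the family matters.

At frequency $t$ we always assume that the parameters $X$, $T$ and $e^{|\tau|}$
are at most $t^Q$. A quantity is \emph{negligible} if it is $O_N(t^{-N})$ for all
$N$, and $\approx$ denotes equality up to a negligible error. By
Lemma~\ref{lem:sources}\textit{(i)} and \eqref{eq:corevol}, the sums below have
$t^{O(1)}$ terms and the integrals are over sets of volume $t^{O(1)}$, so they
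preserve negligible errors.

Fix $\varphi\in C_c^\infty((1/3,3))$ with $0\le\varphi\le1$ and $\varphi=1$ on
$[1/2,2]$. For $\tau\in\RR$, let
\[
  g(y)=\frac{a(y)}{2\pi}\int_{\RR}\varphi(t'/t)e^{it'y}\dd t',\qquad
  G(y)=g(y-\tau)+g(-y-\tau).
\]
Let $W_\tau$ be the integral operator on $\HH^3$ with the symmetric kernel
$-G'(\varrho)/(2\pi\sinh\varrho)$, where $\varrho=\dist(p,q)$. The Selberg
transform of this kernel is $\widehat G(\xi)=\int G(y)e^{-i\xi y}\dd y$. Thus
$W_\tau$ multiplies every eigenfunction on $\HH^3$ with eigenvalue $1+\xi^2$ by
$\widehat G(\xi)$, and it acts on $L^2(\scrM)$ as $\widehat G(\sqrt{\scrL-1})$;
see \cite[Section~3]{Edwards}.

\begin{lem}\label{lem:propagate}
\leavevmode
\begin{enumerate}[(i)]
\item The norm of $W_\tau$ on $L^2(\scrM)$ is $O(1)$.
\item If $Xe^\tau\ge1$, then $W_\tau f_{t,X}\approx e^{-it\tau}f_{t,Xe^\tau}$,
  uniformly on $\HH^3$.
\item Let $0\le\tau\le(1-\eps)\log t$, let $v$ be a source of type $\kappa\ge0$,
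  and let $b$ be tame, with $\kappa e^{-\rho_v}\ll e^{-\tau}$ on $\supp b$. Then
  $W_{-\tau}(be^{it\rho_v})$ and $W_\tau(be^{-it\rho_v})$ are negligible outside
  an $O(1)$-neighbourhood of $\{p[v,\tau]:p\in\supp b\}$.
\end{enumerate}
\end{lem}
\begin{proof}
We have
$\widehat G(\xi)=e^{-i\xi\tau}\widehat g(\xi)+e^{i\xi\tau}\widehat g(-\xi)$ and
$\widehat g(\xi)=\frac1{2\pi}\int\varphi(t'/t)\widehat a(\xi-t')\dd t'$. Hence
$\widehat G$ is bounded on $\RR$ and negligible on $i[-1,1]$. Since $\scrL\ge0$,
this proves \textit{(i)}.

The same formulas give $\widehat G(\xi)\approx e^{-i\xi\tau}$ for
$|\xi-t|\le t/3$. The function $e^{i\xi\rho_v}/w_v$ has eigenvalue $1+\xi^2$, so
Fourier inversion shows that $W_\tau$ maps $F(\rho_v)/w_v$ to $(G*F)(\rho_v)/w_v$
for $F\in C_c^\infty(\RR)$. For $F(y)=a(y-\log X)e^{ity}$, the difference
$G*F-F(\cdot-\tau)$ is negligible and is supported in $|y|\le\log X+|\tau|+4$.
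Summing over $v$ proves \textit{(ii)}.

In \textit{(iii)}, the kernel vanishes unless $|\dist(p,q)-\tau|\le2$, so we may
assume that $\tau\ge3$. The value of either function at $q$ is then an integral
over $t/3\le t'\le3t$ of $O(t)$ times integrals
\[
  \int_{\HH^3}b'(p)\,e^{\pm i(t\rho_v(p)-t'\dist(p,q))}\dd\vol(p),
\]
where $b'$ is tame and supported in $\supp b\cap\{|\dist(\cdot,q)-\tau|\le2\}$.
Let $\vartheta(p)$ be the angle between $n_v(p)$ and the direction of $q$. If
$\vartheta(p)\le e^{-\tau}$ at some point of this set, then
$\dist(q,p[v,\tau])\ll1$. Otherwise Lemma~\ref{lem:phase} applies with $v'=q$ and
$\vartheta_0=e^{-\tau}\ge t^{\eps-1}$.
\end{proof}

Combining part \textit{(iii)} with Lemma~\ref{lem:sources}\textit{(iii)}, we see
that if $1\le e^\tau\le\min\{X,t^{1-\eps}\}$, then
\begin{equation}\label{eq:local}
  W_{-\tau}(\chi_Rf_{t,X})\approx0\quad\text{and}\quad
  W_\tau(\chi_R\overline{f_{t,X}})\approx0\qquad\text{outside }\scrN_{R'}.
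\end{equation}
Both functions vanish outside $\scrN_{R+\tau+3}$.

\begin{prop}\label{prop:monotone}
If $1\le X'\le X\le t^Q$, then $e_R(t,X)\ll_Ne_{R'}(t,X')+t^{-N}$ for every $N$.
\end{prop}
\begin{proof}
By iterating $O(Q)$ times, we may assume that $e^\tau=X/X'\le t^{1/2}$. Let
$\mathsf e=\int_{\scrM}\chi_R|f_{t,X}|^2\ge e_R(t,X)$. By
Lemma~\ref{lem:propagate}\textit{(ii)}, the symmetry of the kernel, and
\eqref{eq:local},
\[
  \mathsf e\approx e^{it\tau}\int_{\Gamma\backslash\scrN_{R'}}
  f_{t,X'}\,W_\tau(\chi_R\overline{f_{t,X}})\dd\vol .
\]
By Lemma~\ref{lem:propagate}\textit{(i)}, the right side is
$O(e_{R'}(t,X')^{1/2}\mathsf e^{1/2})$.
\end{proof}

\begin{lem}\label{lem:orthogonal}
If $\eta\gg t^{\eps-1}$, then
\begin{equation}\label{eq:orthogonal}
  \int_{\scrM}\chi_R|f_{t,X}|^2\dd\vol\approx
  \int_{\scrM}\chi_R\sum_{\ell(v,v')<\eta X}u_{v,t,X}\overline{u_{v',t,X}}\dd\vol .
\end{equation}
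The terms with $v=v'$ contribute $O(X^{\beta-2})$. For $1\le X\le t^Q$,
\begin{equation}\label{eq:first}
  e_R(t,X)\ll\min\{X,t^{1-\eps}\}^{\beta-2}.
\end{equation}
\end{lem}
\begin{proof}
The integral of an invariant function over $\scrM$ is unchanged if we first
average the function against a smooth radial bump on unit balls of $\HH^3$. For a
pair with $\ell(v,v')\ge\eta X$, Lemma~\ref{lem:sources}\textit{(ii)} gives
$\vartheta\gg\max\{\eta,X^{-1}\}$, so each such average is negligible by
Lemma~\ref{lem:phase}. This proves \eqref{eq:orthogonal}. The diagonal terms sum
to $O(X^{\beta-2}\Phi)$ by Lemma~\ref{lem:weight}, and $\Phi$ is integrable. If
$X\le t^{1-\eps}$, we may take $\eta=1/X$, and only the diagonal remains. For
larger $X$, apply Proposition~\ref{prop:monotone}.
\end{proof}

\section{The mean local energy}\label{sec:mean}

In this section we assume also that $\beta\ge\sqrt2$. We show that, on average
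over $t$, the decay in \eqref{eq:first} continues up to $X=t^{1+1/\beta}$. Let
\[
  I_R(U,X)=\int_U^{2U}e_R(t,X)\dd t .
\]

\begin{thm}\label{thm:energy}
For $U\ge1$ and $1\le X\le U^Q$,
\[
  I_R(U,X)\ll U^\eps\bigl(UX^{\beta-2}+U^{\beta-2/\beta}\bigr).
\]
\end{thm}

We begin with a Bessel inequality. Let $b_x$, $x\in\partial\HH^3$, be uniformly
tame functions supported in a ball $\mathcal B$ of fixed radius about $z$. Then
\begin{equation}\label{eq:bessel}
  \int\Bigl|\int_{\HH^3}f(p)b_x(p)(p\cdot x_z)^{it}\dd\vol(p)\Bigr|^2\dd\omega_z(x)
  \ll t^{-2}\int_{\mathcal B}|f|^2\dd\vol .
\end{equation}
Indeed, if $x$ and $x'$ subtend an angle $\vartheta$ at $z$, then by
Lemma~\ref{lem:phase} the corresponding test functions have inner product
$O((1+t\vartheta)^{-3})$, and Schur's test applies.

The next lemma uses \eqref{eq:bessel} to bound certain Dirichlet polynomials by
the local energy.

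\begin{lem}\label{lem:packets}
Fix $M\ge1$, and let $L\ge1$. There are $\Gamma$-equivariant weights
$\psi_v(z,x)\ge0$, $v\in\scrV$, vanishing unless $x_z\cdot v>0$, such that
\begin{equation}\label{eq:psi}
  \psi_v(z,x)\gg1\qquad\text{if }|z\cdot v|\le ML\text{ and }x_z\cdot v\ge L/M,
\end{equation}
and such that the following holds. Put
\begin{align*}
  F_t(z,x)&=\sum_{v\in\scrV}\psi_v(z,x)(x_z\cdot v)^{it},\\
  J(t)&=\int_{\Gamma\backslash\scrN_R}\int_{\Lambda_z(ML^{-\beta})}
  |F_t(z,x)|^2\dd\omega_z(x)\dd\vol(z).
\end{align*}
Then $J(t)\ll L^{\beta^2}$ for all real $t$. If $t\ge1$, $L\le t^Q$ and
$1\le e^\tau\le\min\{t^{1-\eps},L^\beta\}$, then
\begin{equation}\label{eq:J}
  J(t)\ll L^2e_{R'}(t,Le^\tau)+t^{-2}L^{\beta^2}.
\end{equation}
\end{lem}
\begin{proof}
Let $b_z\ge0$ be a fixed smooth radial bump about $z$ which equals $1$ on a ball
whose radius is large in terms of $M$. Define
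\[
  \mathcal Tf(z,x)=\int_{\HH^3}f(p)b_z(p)(p\cdot x_z)^{it}\dd\vol(p).
\]
Only sources with $\rho_v(z)\le\log L+O(1)$ contribute to $\mathcal Tf_{t,L}$.
For $z\in\scrN_R$ there are $O(L^\beta\Phi(z))$ of them. By \eqref{eq:v}, if
$\vartheta$ is the angle at $p$ between $n_v$ and the direction of $x$, then
\[
  \frac{x_z\cdot v}{p\cdot x_z}=x_p\cdot v=e^{\rho_v}-w_v(1+\cos\vartheta).
\]
In particular $x_z\cdot v\le O(L)$. If $x_z\cdot v<c_0L$ for a small constant
$0<c_0<1/M$, then $1+\cos\vartheta\gg1$ on the support of $b_zu_{v,t,L}$. The
phase $\rho_v+\log(p\cdot x_z)$ then has gradient of size $\gg1$, so
$\mathcal Tu_{v,t,L}\ll L^{-1}t^{-2}$. We put $\psi_v=0$ for these sources, and
for those which do not contribute.

For the remaining sources we use \eqref{eq:uhs} and \eqref{eq:vol}, with
$r=(x_z\cdot v)^{-1}\asymp L^{-1}$:
\[
  \mathcal Tu_{v,t,L}=2\pi r\int_0^\infty h^{-2-it}
  \int_{\log(h/r)}^\infty a(\rho-\log L)\,\widetilde b(\rho,h)\,e^{it\rho}\dd\rho\dd h .
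\]
Here $\widetilde b$ is the mean of $b_z$ over $\arg(\zeta-c)$. It is a smooth
function of $|\zeta-c|^2$, so by \eqref{eq:uhs} its $\rho$-derivatives are
bounded on the support of the integrand. Two integrations by parts in $\rho$ give
\[
  \mathcal Tu_{v,t,L}=\frac{2\pi i}{tL}\psi_v\,r^{-it}+O(L^{-1}t^{-2}),\qquad
  \psi_v=Lr\int_0^\infty a\Bigl(\log\frac h{rL}\Bigr)b_z(c+hj)\frac{dh}{h^2}.
\]
These weights are bounded and independent of $t$. The conditions in
\eqref{eq:psi} imply $rL\asymp_M1$ and $|c|\ll_M1$, so \eqref{eq:psi} holds by
our choice of $b_z$. Summing over $v$ gives
\begin{equation}\label{eq:F}
  F_t\ll L^\beta\Phi(z),\qquad
  F_t=\frac{tL}{2\pi i}\mathcal Tf_{t,L}+O\bigl(t^{-1}L^\beta\Phi(z)\bigr)\quad(t\ge1).
\end{equation}
Since $\beta>4/3$, Lemma~\ref{lem:weight} shows that the integral of
$(L^\beta\Phi)^2$ over the domain in $J(t)$ is
\[
  \ll L^{2\beta-\beta(2-\beta)}\int_{\Gamma\backslash\scrN_R}\Phi^3\dd\vol\ll L^{\beta^2}.
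\]
This proves the first bound for $J(t)$, and accounts for the error term in
\eqref{eq:F}.

Now let $z\in\scrN_R$ and $x\in\Lambda_z(ML^{-\beta})\subset\Lambda_z(Me^{-\tau})$.
Up to time $\tau$, the ray from any $p\in\supp b_z$ to $x$ stays within $O(1)$ of
a ray from $z$ to a point of $\Lambda$, and the latter ray lies in $\scrN_R$. By
Lemma~\ref{lem:propagate}\textit{(iii)}, the image of $b_z(p)(p\cdot x_z)^{it}$
under $W_{-\tau}$ is negligible outside $\scrN_{R'}$.
Lemma~\ref{lem:propagate}\textit{(ii)} and the symmetry of the kernel now give
\[
  \mathcal Tf_{t,L}(z,x)\approx
  e^{-it\tau}\,\mathcal TW_{-\tau}\bigl(\mathbf 1_{\scrN_{R'}}f_{t,Le^\tau}\bigr)(z,x).
\]
Integrating \eqref{eq:bessel} over $z\in\scrM$ shows that $\mathcal T$ has norm
$O(t^{-1})$ from $L^2(\scrM)$ to $L^2$ of the unit tangent bundle of $\scrM$.
With Lemma~\ref{lem:propagate}\textit{(i)} and \eqref{eq:F}, this proves
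\eqref{eq:J}.
\end{proof}

\begin{prop}\label{prop:recursion}
Let $1\le L_0\le U^{(1-\eps)/\beta}$ and $1\le X\le L_0U^{1-\eps}$. Then
\[
  I_R(U,X)\ll UX^{\beta-2}
  +U^{3\eps}\Bigl(L_0^{\beta^2-2}+\sup_{L,V}I_{R'}(V,LV^{1-\eps})\Bigr),
\]
where the supremum is over $1\le L\le L_0$ and $U^\eps\le V\le L^\beta$, and is
zero if there are no such pairs.
\end{prop}
\begin{proof}
We may assume that $U$ is large. Put $\eta=U^{\eps-1}$.

\emph{Step 1: reduction to pairs of sources.} Integrate \eqref{eq:orthogonal}
against $\varphi(t/U)\dd t$. The integral in $t$ is $O(U)$, and it is negligible
unless $|\rho_v-\rho_{v'}|\le\eta$. Since $\eta X\le L_0$, we obtain
\begin{equation}\label{eq:pairs}
  I_R(U,X)\ll UX^{\beta-2}+U\sum_LP_L,\qquad
  P_L=X^{-2}\int_{\Gamma\backslash\scrN_{R+1}}m_L(p)\dd\vol(p).
\end{equation}
Here $L$ runs over the powers of $2$ in $[1,\eta X]\subset[1,L_0]$, and $m_L(p)$
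counts the pairs $(v,v')$ such that $L\le\ell(v,v')<2L$, both $\rho_v(p)$ and
$\rho_{v'}(p)$ are within $2$ of $\log X$, and $|\rho_v(p)-\rho_{v'}(p)|\le\eta$.

\emph{Step 2: change of base point.} Let $(v,v')$ be counted by $m_L(p)$, with
$p\in\scrN_{R+1}$. By Lemma~\ref{lem:sources}\textit{(ii)}, the points
$p[v,\log(X/L)]$ and $p[v',\log(X/L)]$ are a bounded distance apart. Let $z$ be
any point of the unit ball about the first of them. Then $z\in\scrN_{R'}$, and
\[
  |z\cdot v|,\,|z\cdot v'|\ll L,\qquad
  \varrho:=\dist(z,p)=\log(X/L)+O(1).
\]
In particular $e^{-\varrho}\ll\eta$. Let $x$ be the endpoint of the ray from $z$
through $p$, so that $p=(\sinh\varrho)x_z+e^{-\varrho}z$. Since
$p\cdot v\asymp p\cdot v'\asymp X$ and $p\cdot(v-v')\ll\eta X$, we have
\[
  x_z\cdot v\asymp x_z\cdot v'\asymp L,\qquad x_z\cdot(v-v')\ll\eta L .
\]
If the cap of radius $\alpha$ about $x$, seen from $z$, misses $\Lambda$, then
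the open half-space over it misses $\scrH$. This gives
$\varrho+\log\tan(\alpha/2)\le\dist(p,\scrH)\le R+1$, so $\alpha\ll\eta$.

Thus, for some constant $M$, we have $|z\cdot v|,|z\cdot v'|\le ML$, and $x$
belongs to the set
\[
  Y(\eta,M)=\bigl\{x\in\Lambda_z(M\eta):\ x_z\cdot v,\ x_z\cdot v'\ge L/M,\quad
  |x_z\cdot(v-v')|\le M\eta L\bigr\},
\]
which depends on $z,v,v'$. We integrate over the unit ball of admissible $z$, and
use $\Gamma$-invariance to let $z$ run over the quotient and $p$ over $\HH^3$.
Polar coordinates about $z$ contribute a factor $O(X^2/L^2)$, so
\begin{equation}\label{eq:PL}
  P_L\ll L^{-2}\int_{\Gamma\backslash\scrN_{R'}}\ \sideset{}{'}\sum_{v,v'}
  \omega_z\bigl(Y(\eta,M)\bigr)\dd\vol(z).
\end{equation}
The sum is over the pairs with $L\le\ell(v,v')<2L$ and
$|z\cdot v|,|z\cdot v'|\le ML$.

\emph{Step 3: passage to a coarser scale.} Let $\eta'=L^{-\beta}$, so that
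$\eta\le\eta'\le1$. We claim that for each pair in \eqref{eq:PL},
\begin{equation}\label{eq:thicken}
  \omega_z\bigl(Y(\eta,M)\bigr)\ll\frac\eta{\eta'}\,\omega_z\bigl(Y(\eta',2M)\bigr).
\end{equation}
On the unit sphere at $z$ we have $x_z\cdot(v-v')=q_0-q_1\cos\vartheta$, where
$\vartheta$ is the angle between $x$ and a fixed direction, $|q_0|\le2ML$, and
$q_1^2-q_0^2=\ell(v,v')^2\asymp L^2$. Hence $|q_1|\asymp L$, and $|q_0/q_1|$ is
bounded away from $1$. It follows that $Y(\eta,M)$ lies within $O(\eta)$ of a
circle.

The functions $x_z\cdot v/L$ and $x_z\cdot v'/L$ are $O(1)$-Lipschitz in $x$. So,
for a small constant $c_1>0$, each cap of radius $c_1\eta'$ centred in
$Y(\eta,M)$ is contained in $Y(\eta',2M)$. Choose a maximal $c_1\eta'$-separated
subset of $Y(\eta,M)$, with $n$ points say. Then
$\omega_z(Y(\eta',2M))\gg n\eta'^2$. The caps about these points cover
$Y(\eta,M)$, and each meets it in a set of area $O(\eta\eta')$. This proves
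\eqref{eq:thicken}.

\emph{Step 4: return to the energy.} Apply Lemma~\ref{lem:packets} with $2M$ and
$R'$ in place of $M$ and $R$. On $Y(\eta',2M)$ we have $\psi_v\psi_{v'}\gg1$ and
$\log(x_z\cdot v)-\log(x_z\cdot v')\ll\eta'$. The Fej\'er kernel
$\int_{-H}^H(1-|t|/H)e^{ity}\dd t$ is non-negative, and is $\gg H$ for
$|y|\le1/H$. Taking $H$ to be a small multiple of $1/\eta'$, we get
\[
  \sideset{}{'}\sum_{v,v'}\mathbf 1_{Y(\eta',2M)}(x)
  \ll\eta'\int_{|t|\le L^\beta}|F_t(z,x)|^2\dd t .
\]
The left side vanishes unless $x\in\Lambda_z(2ML^{-\beta})$, and $J$ is even. So
\eqref{eq:PL} and \eqref{eq:thicken} give
\[
  UP_L\ll U^\eps L^{-2}\int_0^{L^\beta}J(t)\dd t .
\]
For $t\le U^\eps$ we use $J(t)\ll L^{\beta^2}$. We cover the rest of the range by
$O(\log U)$ intervals $[V,2V]$ with $U^\eps\le V\le L^\beta$, and use
\eqref{eq:J} with $e^\tau=V^{1-\eps}$. This is allowed because $L\le t^{1/\eps}$.
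Hence
\[
  UP_L\ll U^{2\eps}\Bigl(L^{\beta^2-2}+\sup_VI_{R'}(V,LV^{1-\eps})\Bigr).
\]
Since $\beta^2\ge2$, summing over $L$ in \eqref{eq:pairs} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Call $\alpha$ admissible if, for all $R$, $Q$ and $\eps$,
\[
  I_R(U,X)\ll U^\eps(UX^{\beta-2}+U^\alpha)\qquad(1\le X\le U^Q).
\]
Let $\alpha_*=\beta-2/\beta\ge0$. By \eqref{eq:first}, the number
$\beta-1>\alpha_*$ is admissible. Suppose that $\alpha>\alpha_*$ is admissible,
and put
\[
  \lambda=\frac{\beta-1}{2-\beta+\beta\alpha}<\frac1\beta,\qquad
  \alpha'=\beta\lambda\alpha=\beta-1-\lambda(2-\beta).
\]
We show that $\alpha'$ is admissible. For small $\eps$ we may apply
Proposition~\ref{prop:recursion} with $L_0=U^\lambda$. For $L$ and $V$ as in that
proposition, $LV^{1-\eps}\le V^{2/\eps}$, so
\begin{align*}
  I_{R'}(V,LV^{1-\eps})&\ll U^{2\eps}\bigl(V^{\beta-1}L^{\beta-2}+V^\alpha\bigr)\\
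  &\ll U^{2\eps}\bigl(L^{\beta^2-2}+L^{\beta\alpha}\bigr)\ll U^{\alpha'+2\eps}.
\end{align*}
Here we used $V\le L^\beta$ and $\beta^2-2<\beta\alpha$. Therefore
$I_R(U,X)\ll UX^{\beta-2}+U^{\alpha'+5\eps}$ for $X\le X'=U^{1+\lambda-\eps}$ and
every $R$. At $X=X'$ the right side is $O(U^{\alpha'+5\eps})$, and
Proposition~\ref{prop:monotone} extends this bound to $X'\le X\le U^Q$.

The map $\alpha\mapsto\alpha'$ is continuous and strictly increasing, fixes
$\alpha_*$, and satisfies $\alpha'<\alpha$ for $\alpha>\alpha_*$. Its iterates
starting from $\beta-1$ therefore decrease to $\alpha_*$. Finitely many steps
give an admissible exponent below $\alpha_*+\eps$, which proves the theorem.
\end{proof}

\section{Bounds on \texorpdfstring{$B(t,T)$ and $Z_{\scrP}(s)$}{B and Z}}\label{sec:bounds}

We now express $B(t,T)$ as a pairing of the waves from the planes and from the
horoball. We may assume that $T$ is large.

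\begin{lem}\label{lem:pairing}
There is a constant $R_0$ with the following property. Let $X,X'\ge1$ with
$XX'=T$, and let $\chi$ be a tame function equal to $1$ on
$\scrN_{R_0}\cap\supp u_{v_\infty,t,X'}$. Then
\[
  4\pi B(t,T)\approx\int_{\HH^3}\chi\,f^1_{t,X}\,u_{v_\infty,t,X'}\dd\vol .
\]
\end{lem}
\begin{proof}
First let $\chi=1$. If $\infty\notin D_C$, then \eqref{eq:vol}, with $r=\rad(C)$
and $\rho'=-\log h$, gives
\begin{align*}
  \int_{\HH^3}u_{v_C,t,X}\,u_{v_\infty,t,X'}\dd\vol
  &=4\pi r\iint_{\rho+\rho'\ge\log(1/r)}a(\rho-\log X)a(\rho'-\log X')e^{it(\rho+\rho')}\dd\rho\dd\rho'\\
  &=4\pi r\int_{\log(1/r)}^\infty(a*a)(y-\log T)e^{ity}\dd y .
\end{align*}
This is the contribution of $C$ to $4\pi B(t,T)$. For the circle with
$\infty\in D_C$, the region of integration is $\rho'-\rho\ge\log(1/r)$ instead.
Integration by parts in $\rho+\rho'$ shows that this term is negligible. So is
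its contribution to $B(t,T)$, since $T$ is large.

It remains to insert $\chi$. Let $p$ lie in the support of
$u_{v_C,t,X}u_{v_\infty,t,X'}$, so that $\rho_C(p)\ge-2$ and $p$ has height at
most $e^2$. If $\rho_C(p)\le2$, then $p\in\scrN_2$. Otherwise, let $q$ be the
point of $\Pi_C$ nearest to $p$, and suppose that the angle at $p$ between the
directions of $q$ and $\infty$ is at least $\pi/2$. Then $p$ is within $O(1)$ of
a point of bounded height on the vertical ray above $q$, and all such points are
at bounded distance from $\scrH$. Thus, for a suitable $R_0$, we have
$|\nabla(\rho_C+\rho_{v_\infty})|\ge\sqrt2$ on the part of the support outside
$\scrN_{R_0}$. The integral against $1-\chi$ is therefore negligible.
\end{proof}

\begin{prop}\label{prop:bilinear}
If $1\le X_0,X_1\le T\le X_0X_1\le Tt^{1-\eps}$ and $T\le t^Q$, then for some $R$
and every $N$,
\[
  B(t,T)\ll_Ne_R^0(t,X_0)^{1/2}\,e_R^1(t,X_1)^{1/2}+t^{-N}.
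\]
\end{prop}
\begin{proof}
Let $e^\tau=X_0X_1/T$, so that $1\le e^\tau\le\min\{X_1,t^{1-\eps}\}$. Apply
Lemma~\ref{lem:pairing} with $\chi=\chi_{R_0}$, and fold the integral to $\scrM$.
With Lemma~\ref{lem:propagate}\textit{(ii)}, this gives
\[
  4\pi B(t,T)\approx\int_{\scrM}\chi_{R_0}f^1_{t,X_1}f^0_{t,T/X_1}\dd\vol
  \approx e^{-it\tau}\int_{\scrM}W_{-\tau}(\chi_{R_0}f^1_{t,X_1})\,f^0_{t,X_0}\dd\vol .
\]
By \eqref{eq:local} we may restrict the last integral to
$\Gamma\backslash\scrN_R$ for some $R$. Now use Cauchy--Schwarz and
Lemma~\ref{lem:propagate}\textit{(i)}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textit{(ii)}]
The exponents are continuous in $\beta$, so we may assume that $\beta>\delta$.
Since $U\ge T^\eps$, the preceding results apply with $Q=1/\eps$, and with an
arbitrarily small $\eps'$ in place of $\eps$. For the first bound, take
$X_0=X_1=(TU^{1-\eps'})^{1/2}$ in Proposition~\ref{prop:bilinear}. Then use
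Cauchy--Schwarz in $t$, and Theorem~\ref{thm:energy} for both families. For the
second bound, take $X_0=U^{1-\eps'}$ and $X_1=T$. Then use \eqref{eq:first} for
$\scrV^0$ and Theorem~\ref{thm:energy} for $\scrV^1$.
\end{proof}

To treat low frequencies we remove the main terms. Let
\[
  A_0(y)=\sum_{s_0\in\scrE}\frac{s_0c_{s_0}}{s_0-1}e^{(s_0-1)y},\qquad
  \Delta=A-A_0,\qquad \Delta_T(y)=\Delta(y)\,(a*a)(y-\log T),
\]
and let $B_0(t,T)=\int\Delta_T(y)e^{ity}\dd y$. For $T\ge1$ and all real $t$,
\begin{equation}\label{eq:B0}
  B_0(t,T)=B(t,T)+O_N\bigl(T^{\delta-1}(1+|t|)^{-N}\bigr),\qquad
  B_0(t,T)\ll T^\eps .
\end{equation}
The first estimate holds because $A_0$ is smooth. For the second, write
\[
  B(t,T)=\frac1{2\pi i}\int_{2+i\RR}\frac{Z_{\scrP}(s)}{s-1}
  \int_{\RR}(a*a)(y-\log T)e^{(s-1+it)y}\dd y\dd s,
\]
and move the contour to $\Ree s=1+\eps$, using \eqref{eq:edwards}. The residues
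add up to $B-B_0$. On the new line $Z_{\scrP}(s)/(s-1)$ is bounded, and the inner
integral is $O(T^\eps(1+|t+\operatorname{Im}s|)^{-2})$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textit{(i)}]
Write $\langle t\rangle=1+|t|$. We claim that for every $\eps>0$,
\begin{equation}\label{eq:B0point}
  B_0(t,T)\ll T^\eps\min\{T,\langle t\rangle\}^{\delta-1}\langle t\rangle^{-1}.
\end{equation}
For $T\ll\langle t\rangle$, this holds because $\Delta_T$ has total variation
$O(T^{\delta-1})$. For $T\ge|t|^{2/\eps}$, it follows from the second estimate in
\eqref{eq:B0}. In the remaining range, use Proposition~\ref{prop:bilinear} with
$X_0=|t|^{1-\eps'}$ and $X_1=T$, and then \eqref{eq:first}, with $\eps'$ and
$\beta-\delta$ small.

Choose $k_0\in C_c^\infty((-1,1))$ whose integer translates sum to $1$, and put
$k_+(y)=\sum_{n\ge0}k_0(y-n)$. Since $A(y)=0$ for $y\le0$, for $\Ree s>\delta$ we
have
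\[
  \frac{Z_{\scrP}(s)}{s-1}=\int_{\RR}k_+(y)A_0(y)e^{-(s-1)y}\dd y
  +\sum_{n\ge0}\int_{\RR}\Delta_{e^n}(y)\frac{k_0(y-n)}{(a*a)(y-n)}e^{-(s-1)y}\dd y .
\]
One integration by parts continues the first term meromorphically, and shows that
it is $O(|t|^{-1})$ at $s=\sigma+it$, $|t|\ge1$. The $n$-th term of the sum is
\[
  \ll_Ne^{(1-\sigma)n}\int_{\RR}|B_0(t',e^n)|\,(1+|t+t'|)^{-N}\dd t' .
\]
By \eqref{eq:B0point}, the sum converges locally uniformly for $\Ree s>1$. For
$1<\sigma\le\delta$ and $\eps<\sigma-1$ we obtain
\[
  Z_{\scrP}(\sigma+it)\ll1+\sum_{n\ge0}e^{(1-\sigma+\eps)n}\min\{e^n,|t|\}^{\delta-1}
  \ll|t|^{\delta-\sigma+\eps}.\qedhere
\]
\end{proof}

\appendix
\section{Smoothing}

Let $k\in C_c^\infty((-1,1))$ be non-negative with integral $1$, and put
$k_H(y)=Hk(Hy)$ for $H\ge1$. Since $A$ is non-decreasing and
$A(y)\ll e^{(\delta-1)y}$, we have
$\Delta_T(y')-\Delta_T(y)\ge-O(T^{\delta-1})(y'-y)$ for $y'\ge y$. Hence
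\begin{equation}\label{eq:smooth}
  |\Delta_T(y)|\le\max_{\pm}|(\Delta_T*k_H)(y\pm H^{-1})|+O(T^{\delta-1}/H).
\end{equation}
Partial summation gives
\begin{equation}\label{eq:partial}
  E_{\scrP}(T)=T\Delta(\log T)-\int_0^{\log T}e^y\Delta(y)\dd y+O(1).
\end{equation}
Note also that $a*a\ge1$ on $[-1,1]$.

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Let $\beta=\max\{\delta,\sqrt2\}$ and $H=T^{\beta/(\beta+2)}$. Then
$\theta-1=(\beta^2-2)/(\beta+2)$, and
\[
  T^{\beta-1}/H=H^{\beta/2}T^{\beta/2-1}=H^{\beta-2/\beta}=T^{\theta-1}.
\]
By \eqref{eq:smooth} and Fourier inversion,
\begin{equation}\label{eq:sup}
  \sup|\Delta_T|\ll\int_0^\infty|B_0(t,T)\widehat k(t/H)|\dd t+T^{\delta-1}/H .
\end{equation}
By \eqref{eq:B0}, the ranges $t\le T^\eps$ and $t\ge HT^\eps$ contribute
$O(T^{2\eps})$, and between them we may replace $B_0$ by $B$. We divide this
middle range into dyadic intervals and apply the first bound of
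Theorem~\ref{thm:main}\textit{(ii)}, in which both exponents of $U$ are
non-negative. This gives $\Delta(\log T)\ll T^{\theta-1+3\eps}$, and
\eqref{eq:count} follows from \eqref{eq:partial}.

For the mean square, let $\beta=\max\{\delta,(1+\sqrt5)/2\}$ and
$H=T^{\beta/(\beta+1)}$. Now $\theta_2-1=(\beta^2-\beta-1)/(\beta+1)$, and
\[
  (T^{\beta-1}/H)^2=H^{\beta-1}T^{\beta-2}=H^{2\beta-2-2/\beta}=T^{2(\theta_2-1)}.
\]
By \eqref{eq:smooth} and Plancherel's theorem,
\[
  \int_{\RR}|\Delta_T(y)|^2\dd y\ll\int_0^\infty|B_0(t,T)\widehat k(t/H)|^2\dd t+(T^{\delta-1}/H)^2 .
\]
Since $2\beta-2-2/\beta\ge0$, the same decomposition and the second bound of
Theorem~\ref{thm:main}\textit{(ii)} show that this is
$O(T^{2(\theta_2-1)+3\eps})$. Applying this on the unit intervals of $y$ in
\eqref{eq:partial} proves \eqref{eq:ms}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ae}]
We define $\scrP_x$ using an isometry which fixes $j$ and sends $x$ to $\infty$.
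For an integer $m\ge1$, let $b_m$ be a smooth bump equal to $1$ on the ball of
radius $m$ about $j$, and put
\[
  B_{x,m}(t,T)=\frac1{4\pi}\int_{\HH^3}b_m\,f^1_{t,T}\,u_{x_j/2,t,1}\dd\vol .
\]
For $t\ge T^\eps$, the bounds \eqref{eq:bessel} and \eqref{eq:first} give
$\int|B_{x,m}(t,T)|\dd\omega_j(x)\ll_mt^{-1}$. Consequently
\[
  \sum_{n\ge1}e^{-\eps n}\int_{e^{\eps n}}^{e^{2n}}|B_{x,m}(t,e^n)|\dd t
\]
is integrable in $x$. For almost every $x\notin\Lambda$, it is therefore finite
for all $m$ and all small rational $\eps>0$.

Fix such an $x$. The proofs of Lemma~\ref{lem:pairing}, \eqref{eq:B0},
\eqref{eq:partial} and \eqref{eq:sup} do not use the dilation in
Remark~\ref{rmk:normalize}, so they apply to $\scrP_x$. For $X'=1$, the set on
which $\chi$ must equal $1$ in Lemma~\ref{lem:pairing} is compact. So, for some
$m$, the function \eqref{eq:B} of $\scrP_x$ differs negligibly from $B_{x,m}$.
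Now \eqref{eq:B0} and \eqref{eq:sup}, with $H=T=e^n$, give
$\Delta(y)\ll e^{2\eps n}$ for $|y-n|\le1$. The result follows from
\eqref{eq:partial}.
\end{proof}

\end{document}
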